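\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
{\theorembodyfont{\rm}
\newtheorem{rem}{Remark}[section]
\newtheorem{defe}{Definition}[section]}
\numberwithin{equation}{section}

\def\qs{$\quad\square$}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\l{{\mathfrak l}}
\def\h{{\mathfrak h}}
\def\g{{\mathfrak g}}
\def\o{\otimes}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\CC{{\cal C}}
\def\F{{\cal F}}
\def\J{{\cal J}}
\def\K{{\cal K}}
\def\PP{{\cal P}}
\def\Hom{\text{\rm Hom}}
\def\End{\text{\rm End}}
\def\Fun{\text{\rm Fun}}
\def\hgt{\text{\rm ht}\,}
\def\ch{\text{\rm ch}\,}

\begin{document}

\title{Classification of dynamical twists for quantum groups at non-roots of unity}
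\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Classical r-matrices}

The Belavin-Drinfeld theorem \cite{BD} has two halves. The first produces a nonskewsymmetric r-matrix on a simple Lie algebra from a nilpotent partial isometry $T$ of the Dynkin diagram, together with a solution of certain linear equations in $\Lambda^2\h$. The second says that there are no other such r-matrices. Schiffmann \cite{S} obtained a similar theorem for dynamical r-matrices, in which $T$ need not be nilpotent.

\subsection{Twists of quantum groups}

The first half was quantized in 1999 by Etingof, Schedler and Schiffmann \cite{ESS}. They attached to each $T$ an explicit element $\J_T$ of the tensor square of $U_q(\g)$, and their main theorem says that $\J_T$ satisfies the dynamical cocycle condition. The construction was later carried over to Kac-Moody algebras \cite{ES} and to small quantum groups \cite{EN,N}.

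The quantum version of the second half would say that there are no other twists. Over $\C[[\hbar]]$ this is known for ordinary twists (see the introduction to \cite{N}). If $q$ is a complex number, there is no classical limit to pass to, and the results we know of are the following.

For $SL_2$, fiber functors are described by bilinear forms \cite{Bi}. The quantum groups with the representation theory of $SL_3$ were classified by Ohn \cite{O}. For the related problem on Hecke symmetries in dimension three, see \cite{Sk}.

Neshveyev and Yamashita \cite{NY} treated all Lie types for \emph{unitary} twists and $q>0$, $q\ne1$. All such twists come from the maximal torus, so nontrivial triples do not appear.

In 2025, Hoshino \cite{Ho} classified, in type $A$, the module categories with the fusion rules of a Levi subgroup. For the maximal torus these are the dynamical twists with base $\l=\h$.

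\subsection{Description of the paper}

We prove both halves for every connected reductive group, every $q\in\C^*$ which is not a root of unity, and every base $\l\subset\h$ (Theorem \ref{mt}). Thus every dynamical twist is gauge equivalent to an explicit twist of the kind found in \cite{ESS}. We assume nothing about unitarity, triangularity, or dependence on $q$.

For $\l=0$ the theorem says that the dimension-preserving fiber functors on the representation category of the quantum group are in bijection with pairs $(T,s)$. Here $T$ is a nilpotent Belavin-Drinfeld triple, and $s$ is an alternating bicharacter on the weight lattice such that
$$s(\mu,T\alpha-\alpha)=q^{-(\mu,\alpha+T\alpha)}$$
for all weights $\mu$ and all $\alpha$ in the domain of $T$. As a consequence, we find all closed Hecke symmetries with the classical Hilbert series, in any dimension.

The classification has three steps. First, the pivotal structure provides highest weight lines for an arbitrary twist, and these lines bring the twist to triangular form. Second, a trace computation shows that the resulting Weyl chamber is adapted to the braiding. Third, in this chamber the cocycle condition reduces to a system of first order equations whose coefficients form a triple.

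\begin{rem}
Several ingredients are borrowed. Equation \eqref{abrr} is the modified ABRR equation of \cite{ESS}, which goes back to \cite{ABRR,JKOS}. Lemma \ref{frob} is a variant of a theorem of McMullen \cite{Mc}, and the use of the pivotal element to find the torus is inspired by \cite{NY}. The matrix $\theta$ of Section \ref{tr} imitates the Cayley transform of \cite{BD}, and the way it produces a triple resembles the linking of vertices in \cite{AS}. We also use a theorem of Heckenberger and Schneider \cite{HS} on coideal subalgebras.
\end{rem}

\begin{rem}
We do not treat roots of unity; for $q=1$ the theorem is false, because of the Jordanian twist. If $T$ has cycles, the twist is a rational function of its parameters, and the poles must be excluded. Proposition \ref{reg} characterizes the excluded values by linear algebra, but we do not list them in closed form for general $T$.
\end{rem}

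\subsection{Contents}

In Section \ref{dt} we fix notation and define triangular twists.

In Section \ref{con} we construct the twists and state the main theorem.

In Section \ref{ex} we prove the cocycle condition.

In Sections \ref{nf}, \ref{st} and \ref{tr} we carry out the three steps of the classification.

In Section \ref{nd} we treat the nondynamical case, and in Section \ref{es} we give examples.

\section{Dynamical twists} \label{dt}

\subsection{Notation on quantum groups}

Let $G$ be a connected complex reductive group with Cartan subalgebra $\h$, character lattice $P$, dominant weights $P^+$, simple roots $\Gamma=\{\alpha_i\}$ and Weyl group $W$. We often write $i$ for $\alpha_i$. Fix a positive definite $W$-invariant $\Q$-valued inner product on $P$. Let $\rho$ be the half-sum of positive roots, and call $\hgt\mu=(2\rho,\mu)$ the \emph{height} of $\mu$. For $\Pi\subset\Gamma$, let $Q_\Pi$ and $W_\Pi$ be the root lattice and Weyl group of the Levi subgroup, and let $N_\mu$ be its irreducible module of highest weight $\mu$.

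Fix $\hbar\in\C\setminus\pi i\Q$ and put $q^r=e^{r\hbar/2}$. Then $q^r\neq1$ for all nonzero $r\in\Q$. Let $U$ be the Drinfeld-Jimbo algebra, with $F_i$ scaled so that
$$[E_i,F_i]=K_i-K_i^{-1},\quad \Delta E_i=E_i\o K_i+1\o E_i,\quad \Delta F_i=F_i\o1+K_i^{-1}\o F_i.$$
Let $U^+,U^-,U^0$ be generated by the $E_i$, $F_i$, $K_i^{\pm1}$ respectively, and let $U_\pm=U^0U^\pm$. The weight of $u$ is denoted by $|u|$, and $\K_i(u)=K_i^{-1}uK_i$.

Let $\CC$ be the category of finite dimensional $P$-graded $U$-modules in which $K_i$ acts on $V[\mu]$ by $q^{(\alpha_i,\mu)}$. Its simple objects $V_\lambda$ have highest weight vectors $v_\lambda$, with dual covectors $v_\lambda^*$. We use the following standard facts \cite{Ja,Lu}.

\medskip
(F1) There are operators $\ell_i,r_i$ on $U^+$ with $\ell_iE_k=r_iE_k=\delta_{ik}$ and
\begin{gather*}
\ell_i(uu')=q^{(\alpha_i,|u'|)}\ell_i(u)u'+u\,\ell_i(u'),\qquad r_i(uu')=r_i(u)u'+q^{(\alpha_i,|u|)}u\,r_i(u'),\\
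[u,F_i]=\ell_i(u)K_i-K_i^{-1}r_i(u),\qquad \Delta u=1\o u+\textstyle\sum_iE_i\o\ell_i(u)K_i+\dots
\end{gather*}
The $\ell_i$ commute with the $r_k$, and only constants are killed by all $\ell_i$.

\medskip
(F2) The braiding is $c=\text{flip}\circ q^\Omega\Theta$. Here $q^\Omega=q^{(\mu,\nu)}$ on $V[\mu]\o V'[\nu]$, and $\Theta=1+\sum E_i\o F_i+\dots$ is a weight zero series in $U^+\o U^-$. The relation $q^\Omega\Theta\,\Delta F_k=\Delta^{op}F_k\,q^\Omega\Theta$ means that
\begin{equation} \label{th}
\ell_k\Theta=F_k\,\K_k^{-1}(\Theta),\qquad r_k\Theta=\K_k^{-1}(\Theta)\,F_k,
\end{equation}
where $\ell_k,r_k,\K_k$ act in the first component and $F_k$ lies in the second. The right partial quantum trace is taken with $q^{2\rho}$. Applied to $c_{V_\lambda,V_\lambda}$ it gives $q^{(\lambda,\lambda+2\rho)}$.

\medskip
(F3) Call $\lambda\in P^+$ \emph{$\Pi$-large} if it is orthogonal to $\Pi$ and $(\lambda,\alpha_i)$ is sufficiently large for $i\notin\Pi$. Fix $V$, and let $\lambda,\kappa$ be $\Pi$-large. To morphisms $\psi:V_\lambda\o V\to V_{\lambda+\mu}$ and $\phi:V_{\kappa+\mu}\to V\o V_\kappa$ attach
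$$\psi^\flat=v^*_{\lambda+\mu}\psi(v_\lambda\o\,\cdot\,)\in V[\mu]^*,\qquad \phi^\flat=(1\o v_\kappa^*)\phi(v_{\kappa+\mu})\in V[\mu].$$
Then $\langle\psi^\flat,\phi^\flat\rangle$ is a perfect pairing of the two spaces of morphisms, and their dimension is the multiplicity of $N_\mu$ in $V$.

\medskip
(F4) Let $v^-$ be the lowest weight vector of $V_\nu^*$. Any $v\in V[\mu]$ is the image of $v_\lambda\o v^-$ under a morphism $V_\lambda\o V_\nu^*\to V$, for all large $\lambda,\nu$ with $\lambda-\nu=\mu$. The dual statement holds for covectors and morphisms $V\to V_\nu^*\o V_\kappa$. For each fixed $\mu$, an element of $U^\pm$ which kills $V[\mu]$ for all $V$ is zero.

\medskip
Call $e\in U$ a \emph{root element} if its weight is a root $\beta$ and $[e,e']=K_\beta-K_\beta^{-1}$ for some $e'$ of weight $-\beta$. Lusztig's root vectors are root elements.

\begin{thm}[\cite{HS}, Theorem 7.3] \label{hs}
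Let $\PP\subset U_\pm$ be a subalgebra containing $U^0$ with $\Delta\PP\subset U_\pm\o\PP$. Then $\PP$ is generated by $U^0$ and root elements.
\end{thm}

More precisely, \cite{HS} uses the opposite coproduct and shows that $\PP=U^+[w]U^0$ for some $w\in W$ if $\PP\subset U_+$. The case of $U_-$ follows by applying the antipode and the Chevalley involution. The scaling of the inner product on the simple factors is immaterial: applying the $\ell_i$ of one factor at a time shows that $\PP$ is the product of its intersections with the factors.

\subsection{Dynamical twists and tensor functors}

Let $\l\subset\h$ be any subspace, and let $\Lambda$ be the image of $P$ in $\l^*$. Denote the projection $P\to\Lambda$ by $\mu\mapsto\bar\mu$, and its kernel by $P_0$.

\begin{defe}
A \emph{dynamical twist over $\l$} is a family of invertible $\l$-invariant operators $\J(x)$, $x\in\Lambda$, on the spaces $V\o V'$, which is natural in $V,V'\in\CC$, equals $1$ if $V$ or $V'$ is trivial, and satisfies
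\begin{equation} \label{coc}
\J^{12,3}(x)\J^{12}(x)=\J^{1,23}(x)\J^{23}(x+h^{(1)}).
\end{equation}
\end{defe}

As usual, $h^{(1)}$ is the $\l$-weight of the first component. The cocycle condition of \cite{ESS} becomes \eqref{coc} after the substitution $\lambda=\lambda_0+\hbar(x+\frac12h^{(1)}+\frac12h^{(2)})$. For $\l=0$ we get ordinary twists.

Let $\B$ be the tensor category of $\Lambda\times\Lambda$-graded vector spaces with finite dimensional rows and columns, with $(B\o B')_{xz}=\bigoplus_yB_{xy}\o B'_{yz}$. A dynamical twist is a tensor structure on the functor $\F:\CC\to\B$ for which $\F(V)_{xy}$ is the subspace of $V$ of $\l$-weight $y-x$. Conversely, every tensor functor with these dimensions comes from a twist. Two twists are \emph{gauge equivalent} if their tensor functors are isomorphic.

The dimensions do not change if $P\to\Lambda$ is composed with an element of $W$. So we can also compare twists over $W$-conjugate subspaces $\l$.

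\subsection{Triangular twists}

Let $b:P\times P\to\C^*$ be a bicharacter, and put $s(\mu,\nu)=b(\mu,\nu)/b(\nu,\mu)$. Let $L_\mu\in\B$ have $\C$ in the positions $(x,x+\bar\mu)$ and zero elsewhere. We identify $L_\mu\o L_\nu$ with $L_{\mu+\nu}$ by means of the scalar $b(\mu,\nu)$.

Put $\A_\pi=\Hom(L_0,L_\pi)$, and identify it with $\Hom(L_\nu,L_{\pi+\nu})$ by tensoring with $L_\nu$ on the right. Then $\A=\bigoplus\A_\pi$ is a graded algebra, and tensoring with $L_\mu$ on the left is an automorphism $\sigma_\mu$ of $\A$. Explicitly, $\A_\pi=\Fun(\Lambda)z_\pi$ for $\pi\in P_0$, the other $\A_\pi$ vanish, and
$$z_\pi z_{\pi'}=b(\pi,\pi')z_{\pi+\pi'},\qquad \sigma_\mu(a(x)z_\pi)=s(\mu,\pi)\,a(x+\bar\mu)z_\pi.$$
For homogeneous elements we have
\begin{equation} \label{comm}
a'a=\sigma_{|a'|}(a)\,a'.
\end{equation}
The subalgebra $\A_0=\Fun(\Lambda)$ is central. The fiber $\A(x)$ of $\A$ at $x\in\Lambda$ is a graded division algebra.

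Consider a formal series
$$j=1+\sum_{\beta,\gamma>0}j_{\beta\gamma},\qquad j_{\beta\gamma}\in\A_{\beta-\gamma}\o U^+[\beta]\o U^-[-\gamma].$$
We abbreviate it as $j=\sum a\o u\o f$, and mark a second copy by primes. We call $j$ \emph{homogeneous} if $j_{\beta\gamma}=0$ unless $\hgt\beta=\hgt\gamma$.

Write $\F(V)=\bigoplus V[\mu]\o L_\mu$. Define $J:\F(V)\o\F(V')\to\F(V\o V')$ to act on $V[\mu]\o V'[\nu]$ by $\sigma_\mu(j)$. In ordinary terms, $J$ is the operator
\begin{equation} \label{expl}
\J(x)(v\o v')=b(\mu,\nu)\sum a(x+\bar\mu)\,b(\mu,|a|)\,b(|a|,\nu)\;uv\o fv',
\end{equation}
where $a(x)$ is the coefficient of $z_{|a|}$ in $a$. A dynamical twist of this form is called \emph{triangular}.

In this notation \eqref{coc} reads $J^{12,3}J^{12}=J^{1,23}\sigma_{h^{(1)}}(J^{23})$. By \eqref{comm} and (F4), it is equivalent to the identity
\begin{equation} \label{star}
\sum a'\sigma_\kappa(a)\o\big(\Delta(u)(u'\o f')\big)\o f=\sum a'\sigma_\kappa(a)\o u'\o\big(\Delta(f')(u\o f)\big).
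\end{equation}
Here the outer components lie in $U^+$ and $U^-$, and the middle one is applied to an arbitrary vector of arbitrary weight $\kappa$.

\section{The twist $\J_{T,b,\vartheta}$} \label{con}

\subsection{Belavin-Drinfeld data}

A \emph{generalized triple} is a bijection $T:\Gamma_1\to\Gamma_2$ between subsets of $\Gamma$ which preserves the inner product. Let $\Gamma_3$ be the union of the cycles of $T$. The triple is \emph{nilpotent} if $\Gamma_3$ is empty.

\begin{defe}
A \emph{Belavin-Drinfeld datum over $\l$} consists of a generalized triple $T$ with $T\alpha_k-\alpha_k\in P_0$ for all $k\in\Gamma_1$, a bicharacter $b$, and functions $\vartheta_k:\Lambda\to\C^*$, $k\in\Gamma_1$, such that the elements $\theta_k=\vartheta_kz_{T\alpha_k-\alpha_k}$ satisfy
\begin{equation} \label{eig}
\sigma_\mu(\theta_k)=q^{-(\mu,\alpha_k+T\alpha_k)}\theta_k,\qquad\mu\in P.
\end{equation}
\end{defe}

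Such functions exist if and only if
\begin{equation} \label{seq}
s(\mu,T\alpha_k-\alpha_k)=q^{-(\mu,\alpha_k+T\alpha_k)},\qquad\mu\in P_0,\ k\in\Gamma_1.
\end{equation}
In this case they are determined by the numbers $\vartheta_k(0)\in\C^*$, which are arbitrary.

\subsection{The construction of the twist}

Let $\A_T$ be the algebra with basis $\theta^{[\beta]}$, $\beta\in\Z\Gamma_1$, and product
$$\theta^{[\beta]}\theta^{[\gamma]}=q^{(\beta,\gamma+T\gamma)}\theta^{[\beta+\gamma]}.$$
Give $\theta^{[\beta]}$ the degree $T\beta-\beta$. The degree zero part is central. It is the ring $\C[t^{\pm1}]$ of Laurent polynomials in the elements $t_O=\theta^{[\sum_{\alpha\in O}\alpha]}$, where $O$ runs over the cycles of $T$. Every nonzero graded component is free of rank one over $\C[t^{\pm1}]$.

For any datum, \eqref{comm} and \eqref{eig} give a graded homomorphism $\A_T\to\A$ with $\theta^{[\alpha_k]}\mapsto\theta_k$. We write $\theta_k$ for $\theta^{[\alpha_k]}$ as well. The $t_O$ become nowhere vanishing functions $t_O(x)$.

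Let $T:U^+\to U^+$ be the algebra homomorphism which sends $E_k$ to $E_{Tk}$ for $k\in\Gamma_1$ and kills the other generators. Put $\tau(a\o u\o f)=\theta^{[|u|]}a\o Tu\o f$, which is understood to be zero if $|u|\notin\N\Gamma_1$. Define $j_T$ to be the solution with constant term $1$ of
\begin{equation} \label{abrr}
j_T=\tau(\Theta j_T).
\end{equation}

This equation is solved by induction on the height, in power series in the $\theta_k$, and the solution is homogeneous. For a suitable $N$, the operator $\tau^N$ acts on terms with a given $|u|\ne0$ either by zero or by a nonconstant monomial in the $t_O$ times a power of $q$. Inverting $1-\tau$ through $1-\tau^N$, we see that $j_T$ has coefficients in $\A_T\o_{\C[t^{\pm1}]}\C(t)$.

A datum is \emph{regular} if these coefficients have no poles at the points $t(x)$, $x\in\Lambda$. Then $j_T$ specializes to a series over $\A$, and we denote the operator \eqref{expl} by $\J_{T,b,\vartheta}$. If $T$ is nilpotent, every datum is regular, and $j_T=\tau(\Theta\,\tau(\Theta\cdots))$ is a finite expression.

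\begin{rem}
Let $\l$ be the common kernel of the $T\alpha_k-\alpha_k$, and let $b$ be the Cartan part $q^Z$ of the twist of \cite{ESS}. Then \eqref{abrr} is the modified ABRR equation of that paper with its Cartan factors removed. We will not need this comparison.
\end{rem}

\subsection{The main theorem}

\begin{thm} \label{mt}
Let $G$ be a connected reductive group, let $q$ not be a root of unity, and let $\l\subset\h$ be any subspace.

(i) For every regular datum over $\l$, the operator $\J_{T,b,\vartheta}$ is a dynamical twist.

(ii) Every dynamical twist over $\l$ is gauge equivalent to $\J_{T,b,\vartheta}$ for a regular datum over a $W$-conjugate of $\l$.

(iii) For $\l=0$, this gives a bijection between gauge classes of twists and pairs $(T,s)$, where $T$ is a nilpotent triple and $s$ is an alternating bicharacter on $P$ satisfying \eqref{seq} for all $\mu\in P$.
\end{thm}

Part (i) is proved in Section \ref{ex}, part (ii) in Sections \ref{nf}--\ref{tr}, and part (iii) in Section \ref{nd}.

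\section{Proof of the cocycle condition} \label{ex}

\subsection{The first order equations}

On series $\sum a\o u\o f$, let $\ell_i,r_i,\K_i$ act on $u$, and let $\theta_k$ and $F_k$ multiply $a$ and $f$ on the left. Put
$$D_{Tk}=\theta_k\K_k(r_k+F_k),\qquad D^0_{Tk}=\theta_k\K_kr_k,\qquad D_i=D_i^0=0\ \text{ for }i\notin\Gamma_2.$$
We will study the system
\begin{equation} \label{E}
\ell_ij=D_ij,\qquad i\in\Gamma.
\end{equation}

\begin{lemma} \label{univ}
The series $j_T$ satisfies \eqref{E}.
\end{lemma}

{\it Proof.} The homomorphism $T$ is compatible with the skew derivations, and
$$\theta^{[\beta+\alpha_k]}=q^{-(\alpha_k,\beta+T\beta)}\theta_k\theta^{[\beta]}=q^{-(\beta,\alpha_k+T\alpha_k)}\theta^{[\beta]}\theta_k.$$
Hence $\ell_{Tk}\tau=\theta_k\K_k\tau\K_k\ell_k$ and $r_{Tk}\tau=\tau\K_{Tk}\theta_k\K_kr_k$. Also $\ell_i\tau=r_i\tau=0$ for $i\notin\Gamma_2$. By (F1) and \eqref{th}, for any series $j$ we have
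$$\ell_k(\Theta j)=F_k\K_k^{-1}(\Theta j)+\Theta\,\ell_kj,\qquad r_k(\Theta j)=\K_k^{-1}(\Theta)(r_k+F_k)j.$$
For $j=j_T=\tau(\Theta j)$ these formulas give
$$\ell_{Tk}j=\theta_k\K_k\big(F_kj+\tau\K_k(\Theta\,\ell_kj)\big),\qquad r_kj=\tau\K_k(\Theta\,D_kj).$$
So the series $\delta_i=(\ell_i-D_i)j$ satisfy $\delta_{Tk}=\theta_k\K_k\tau\K_k(\Theta\delta_k)$, and $\delta_i=0$ for $i\notin\Gamma_2$. The right side raises the order in the variables $\theta$, so all $\delta_i$ vanish. \qs

\medskip
A \emph{singular vector} is an element $\delta\in\A\o U^+$ without constant term such that $\ell_i\delta=D_i^0\delta$ for all $i$.

\begin{prop} \label{reg}
For a datum, the following are equivalent:

(a) it is regular;

(b) the system \eqref{E} has a homogeneous solution over $\A$ with constant term $1$;

(c) all singular vectors are zero.

\noindent In this case the solution in (b) is the specialization of $j_T$.
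\end{prop}

{\it Proof.} Lemma \ref{univ} shows that (a) implies (b).

Assume (b). Let $\delta$ be a singular vector with $n$ letters, and put $\delta(i_1,\dots,i_n)=\ell_{i_n}\cdots\ell_{i_1}\delta\in\A$. By (F1), this element is zero if $i_1\notin\Gamma_2$, and it is a multiple of $\delta(i_2,\dots,i_n,T^{-1}i_1)$ otherwise. Iterating, we find that $\delta$ involves only the $E_k$ with $k\in\Gamma_3$. The part of $j$ which involves only generators from $\Gamma_3$ again satisfies \eqref{E}. So we may assume that $\Gamma=\Gamma_3$.

Fix $x$. Pairing with the last component of $j$ defines a map of graded right $\A(x)$-modules
$${\bf j}:\A(x)\o(U^-)^*\to\A(x)\o U^+,$$
where $(U^-)^*$ is the graded dual. This map preserves heights. Writing $(\xi F_k)(f)=\xi(F_kf)$, we get from \eqref{E} that
$$(\ell_{Tk}-D^0_{Tk})\,{\bf j}(\xi)=\theta_k\K_k\,{\bf j}(\xi F_k).$$
If $\xi$ has positive height and all $\xi F_k$ vanish, then $\xi=0$. So ${\bf j}$ is injective, by induction on the height. By comparison of ranks it is bijective. If $\delta={\bf j}(\xi)$ is singular, then all $\xi F_k$ vanish, so $\delta=0$. This proves (c).

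Assume (c). Each weight component of the map $(\ell_i-D_i^0)_i$ on the part of $\A_T\o U^+$ of a given positive height is a matrix over $\C[t^{\pm1}]$. It is injective at $t(x)$, so it has a left inverse which is regular at $t(x)$. By Lemma \ref{univ} and induction on the height, $j_T$ is regular at $t(x)$. This proves (a).

Finally, the lowest term of the difference of two solutions consists of singular vectors, so the solution is unique. \qs

\subsection{Proof of part (i)}

Let $j$ be the specialization of $j_T$. Let $X$ and $Y$ be the left and right sides of \eqref{star}. Extend $D_i$ to three components, replacing $F_k$ by $\Delta F_k$ in the last two. We claim that both $X$ and $Y$ are killed by all $\ell_i-D_i$. Since their terms with first component $1$ agree, Proposition \ref{reg}(c) will then give $X=Y$.

For $Y$, apply $\Delta$ to the last component of \eqref{E}. For $X$ we use the identity
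$$(\ell_i\o1)\Delta u=\Delta(\ell_iu)(1\o K_i),$$
which follows from coassociativity. If $i\notin\Gamma_2$, it gives $\ell_iX=0$ at once.

Let $i=Tk$. Expand $(\ell_i-D_i)X$ by the product rules, and combine the terms in which $u'$ is differentiated by means of \eqref{E} for the primed copy of $j$. By \eqref{comm} and \eqref{eig},
$$\theta_ka'\sigma_\kappa(a)=q^{(\kappa+|u'|+|f'|,\,\alpha_i+\alpha_k)}a'\sigma_\kappa(\theta_ka).$$
We obtain $(\ell_i-D_i)X=\sum q^{(\alpha_i,|u'|)}a'\sigma_\kappa(Z)(u'\o f'\o1)$, where
\begin{align*}
Z={}&\sum a\o\Delta(\ell_iu)(1\o K_i)\o f\\
&+\sum\theta_ka\o\big(B(u)\o f-\Delta(K_k^{-1}u)\o F_kf\big)(K_k\o K_kK_i\o1),\\
B(u)={}&[\Delta u,K_k^{-1}\o F_k]-(K_k^{-1}r_k\o1)\Delta u.
\end{align*}
Applying $\Delta$ to the formula for $[u,F_k]$ in (F1), we find $B(u)=-\Delta(K_k^{-1}r_ku)$. Therefore
$$Z=\big((\Delta\o1)(\ell_ij-D_ij)\big)(1\o K_i\o1)=0.$$
Part (i) is proved. \qs

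\section{Reduction to triangular form} \label{nf}

In this section $\F:\CC\to\B$ is the tensor functor of an arbitrary dynamical twist.

\subsection{The pivotal automorphism}

The category $\B$ has an evident pivotal structure. Comparing it with that of $\CC$, we obtain a tensor automorphism
$$\Phi:\ \F(V)\xrightarrow{\F(q^{2\rho})}\F(V^{**})\cong\F(V)^{**}=\F(V).$$
It commutes with all isomorphisms of tensor functors. The functor $\F$ takes the right partial quantum trace to the ordinary partial trace with $\Phi$ inserted. In particular,
\begin{equation} \label{trace}
\sum_y\text{tr}\,\big(\Phi|_{\F(V)_{xy}}\big)=(\ch V)(q^{2\rho}),\qquad x\in\Lambda.
\end{equation}

\subsection{Tops}

\begin{defe}
Let $\Pi\subset\Gamma$. A \emph{$\Pi$-top} of $\F$ is a family of idempotents $p_\nu\in\End\,\F(V_\nu)$, $\nu\in P^+$, which commute with $\Phi$ and have the following properties.

(a) The image $\F^\circ(V_\nu)$ of $p_\nu$ has dimension $\dim N_\nu$ in the positions $(x,x+\bar\nu)$, and is zero elsewhere.

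(b) The tensor structure identifies $p_\nu\o p_{\nu'}$ with the idempotent which equals $p_\zeta$ on the summands $V_\zeta\subset V_\nu\o V_{\nu'}$ with $\zeta\in\nu+\nu'-Q_\Pi$, and equals zero on the other summands.
\end{defe}

We extend $\F^\circ$ additively to a direct summand of the functor $\F$. If $\lambda$ is orthogonal to $\Pi$, then $\F^\circ(V_\lambda)$ is invertible, and its tensor product with $\F^\circ(V_\nu)$ in either order is $\F^\circ(V_{\lambda+\nu})$.

The tensor structure, the inclusions and the projections give maps
$$\Psi_\lambda:\F^\circ(V_\lambda)\o\F(V)\to\F^\circ(V_\lambda\o V),\qquad \Psi'_\kappa:\F^\circ(V\o V_\kappa)\to\F(V)\o\F^\circ(V_\kappa).$$
They commute with $\Phi$.

\begin{lemma} \label{zig}
If $\lambda$ is $\Pi$-large, then $\Psi_\lambda$ is an isomorphism.
\end{lemma}

{\it Proof.} Let $\kappa$ be $\Pi$-large, and consider $(\Psi_\lambda\o1)(1\o\Psi'_\kappa)$. Its matrix entry corresponding to $\phi:V_{\kappa+\mu}\to V\o V_\kappa$ and $\psi:V_\lambda\o V\to V_{\lambda+\mu'}$ is
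$$(p_{\lambda+\mu'}\o p_\kappa)\,\F\big((\psi\o1)(1\o\phi)\big)\,(p_\lambda\o p_{\kappa+\mu}).$$
By (b), this is the map $\F^\circ(V_{\lambda+\kappa+\mu})\to\F^\circ(V_{\lambda+\kappa+\mu'})$ induced by a morphism between these two simple modules. So it is zero for $\mu\ne\mu'$. For $\mu=\mu'$ it is a scalar, and evaluation on highest weight vectors shows that the scalar is $\langle\psi^\flat,\phi^\flat\rangle$.

By (F3) the composition is an isomorphism, so $\Psi_\lambda$ is surjective. Each row of its source and of its target has dimension $\dim V$. \qs

\subsection{Existence of a $\emptyset$-top}

Let $R_\Pi=\Z[Q_\Pi]^{W_\Pi}$, with basis $N_\mu$, $\mu\in Q_\Pi$. Let $\Z[\C^*]$ be the group ring of the abstract group $\C^*$, with basis $[y]$, and let $\text{ev}:\Z[\C^*]\to\C$ send $[y]$ to $y$.

\begin{lemma} \label{frob}
Let $\chi:R_\Pi\to\Z[\C^*]$ be a ring homomorphism which takes each irreducible $N$ to a sum of $\dim N$ basis elements. Suppose that $\text{\rm ev}\circ\chi$ is evaluation at a homomorphism $\xi:Q_\Pi\to q^\Q$. Then
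$$\chi(N)=\sum_\mu\dim N[\mu]\cdot[\xi(\mu)].$$
\end{lemma}

{\it Proof.} Let $\psi^n$ be the Adams operations on both rings, which raise group elements to the $n$-th power. Let $d$ be a unitary character of the discrete group $\C^*$. Then $d\circ\chi$ is evaluation at some $\xi_d:Q_\Pi\to\C^*$, and $|d\chi(N')|\le\dim N'$ for all irreducible $N'$.

By the Weyl character formula, $\psi^nN$ is a signed sum of at most $\dim N$ irreducibles, whose dimensions grow polynomially in $n$. So $\sum_\mu\dim N[\mu]\,\xi_d(\mu)^n$ grows at most polynomially. This forces $|\xi_d(\mu)|\le1$ for all weights $\mu$ of $N$. Hence $|d\chi(\psi^nN)|\le\dim N$ for all $d$ and $n$.

By Fourier inversion, all coefficients of $\chi(\psi^{pn}N)$ and of $\psi^p\chi(\psi^nN)$ are at most $\dim N$ in absolute value. If $p$ is prime, both elements are congruent to $\chi(\psi^nN)^p$ modulo $p$. So they are equal for $p>2\dim N$. It follows that $\chi(\psi^nN)=\psi^n\chi(N)$ for all $n$ prime to $m=(2\dim N)!$.

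Write $\chi(N)=\sum[y_i]$, take $n=1,1+m,1+2m,\dots$, and apply ev. By the Vandermonde determinant, for every $y\in\C^*$ we get
$$\sum_{\xi(\mu)^m=y}\dim N[\mu]\,\xi(\mu)=\sum_{y_i^m=y}y_i.$$
The group $q^\Q$ is torsion free. So if the left sum is nonempty, it is $n_y$ times a single value $\xi(\mu)$, where $n_y$ is the sum of the multiplicities. The right side is then $\xi(\mu)$ times a sum of roots of unity. It must have at least $n_y$ terms, and it has exactly $n_y$ only if all of them equal $\xi(\mu)$. Since $\sum n_y=\dim N$, equality holds for every $y$. \qs

\begin{prop} \label{top}
After replacing $\l$ by a $W$-conjugate, $\F$ has a $\emptyset$-top.
\end{prop}

{\it Proof.} Choose an injective homomorphism $\Lambda\to\mathbb R$. After conjugation we may assume that it is nonnegative on the simple roots. Let $\Pi=\Gamma\cap P_0$. The projections of $\F(V_\nu)$ to the positions $(x,x+\bar\nu)$ form a $\Pi$-top.

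Consider difference operators on $\Lambda$ with coefficients in $\Z[\C^*]$, and let $\nabla_y$ be the shift by $y$. To an object $B\in\B$ with an automorphism $\Phi$ attach the operator $[B]$ in which the coefficient of $\nabla_y$ at $x$ is the sum of the eigenvalues of $\Phi$ on $B_{x,x+y}$, taken in $\Z[\C^*]$. Then $[B\o B']=[B][B']$.

By property (b), the map $N_\nu\mapsto[\F^\circ(V_\nu)]$, $\nu\in P^+$, is multiplicative. It takes $N_\lambda$ to an invertible operator if $\lambda$ is orthogonal to $\Pi$. So it extends to a homomorphism $\Xi$ on the whole ring $\Z[P]^{W_\Pi}$. We have $\Xi(N_\nu)=\chi_\nu(x)\nabla_{\bar\nu}$, where $\chi_\nu(x)$ is a sum of $\dim N_\nu$ basis elements. Lemma \ref{zig} gives $[\F(V)]=\Xi(\ch V)$.

After applying ev, the ring $\C[P]^{W_\Pi}$ acts on $\Fun(\Lambda)$. By \eqref{trace}, the submodule generated by the function $1$ is supported on the orbit $Wq^{2\rho}$. The subring $R_\Pi$ acts by multiplication operators, so evaluation at $x$ is a nonzero $R_\Pi$-eigenfunctional on this submodule. Therefore Lemma \ref{frob} applies for each $x$, and gives
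\begin{equation} \label{chi}
\chi_\nu(x)=\sum_\mu\dim N_\nu[\mu]\cdot[q^{(2w_x\rho,\mu)}],\qquad\nu\in Q_\Pi,
\end{equation}
for some $w_x\in W$. We may assume that $w_x\rho$ is positive on $\Pi$.

Choose a total order on the group $\C^*/\text{torsion}$ in which $q>1$. The \emph{leading part} of a sum of basis elements is the sum of its maximal terms. Leading parts are multiplicative.

Given $\nu,\nu'\in P^+$, choose a $\Pi$-dominant $\nu''$ with $\nu+\nu'+\nu''\in Q_\Pi$. By \eqref{chi}, the leading part of $\Xi(N_\nu N_{\nu'}N_{\nu''})$ at $x$ is the single term $[q^{(2w_x\rho,\nu+\nu'+\nu'')}]$. This term does not occur in $\Xi(N_\zeta N_{\nu''})$ for any lower summand $N_\zeta$ of $N_\nu\o N_{\nu'}$. Hence every $\chi_\nu(x)$ has a single leading term, and the leading term of $\chi_\nu(x)\chi_{\nu'}(x+\bar\nu)$ is that of $\chi_{\nu+\nu'}(x)$. The spectral projections of $\Phi$ on $\F^\circ(V_\nu)$ belonging to the leading terms form a $\emptyset$-top. \qs

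\subsection{The triangular form}

\begin{prop} \label{tri}
A $\emptyset$-top determines an isomorphism of $\F$ with the functor of a triangular twist, under which $\F^\circ(V_\lambda)=v_\lambda\o L_\lambda$. The automorphism $\Phi$ acts on $V[\mu]\o L_\mu$ by a function $\Phi_\mu:\Lambda\to\C^*$, and $\Phi_{\mu+\nu}(x)=\Phi_\mu(x)\Phi_\nu(x+\bar\mu)$.
\end{prop}

{\it Proof.} The isomorphisms $\F^\circ(V_\lambda)\o\F^\circ(V_\nu)\cong\F^\circ(V_{\lambda+\nu})$ define a 2-cocycle on $P^+$ with values in $\Fun(\Lambda,\C^*)$. The monoid $P^+$ has the same cohomology as $P$ \cite[X.4]{CE}, and $H^2(P,\Fun(\Lambda,\C^*))=H^2(P_0,\C^*)$ by Shapiro's lemma. Since $P_0$ is a direct summand of $P$, the class is represented by a constant bicharacter $b$. So we may identify $\F^\circ(V_\lambda)$ with $L_\lambda$. The action of $\Phi$ on these objects is a 1-cocycle on $P^+$, which extends to a 1-cocycle $\Phi_\mu$ on $P$.

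Put $\F_0(V)=\bigoplus V[\mu]\o L_\mu$. For large $\lambda,\kappa$, the maps $\psi^\flat$ and $\phi^\flat$ give identifications
$$\F^\circ(V_\lambda\o V)=L_\lambda\o\F_0(V),\qquad\F^\circ(V\o V_\kappa)=\F_0(V)\o L_\kappa.$$
Write $\Psi_\lambda=1\o g_\lambda$ and $\Psi'_\kappa=g'_\kappa\o1$. The proof of Lemma \ref{zig} shows that $g_\lambda g'_\kappa=1$. So $g=g_\lambda=(g'_\kappa)^{-1}$ depends on neither $\lambda$ nor $\kappa$. It is an isomorphism of functors $\F\to\F_0$, and it turns $\Phi$ into the functions $\Phi_\mu$. Transport the tensor structure along $g$, and call the result $J$.

Consider $\Psi_{\lambda'}$ for the module $V_\lambda\o V$, restricted to $L_{\lambda'}\o L_\lambda\o\F(V)$. By property (b), it equals $\Psi_{\lambda'+\lambda}$ followed by the map induced by $V_{\lambda'+\lambda}\subset V_{\lambda'}\o V_\lambda$. Under our identifications the latter map is $v\mapsto v_\lambda\o v$. Together with the dual argument for $\Psi'$, this gives
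\begin{equation} \label{norm}
J(v_\lambda\o v)=v_\lambda\o v,\qquad(1\o v_\kappa^*)J=1\o v_\kappa^*
\end{equation}
for all dominant $\lambda,\kappa$. The cocycle condition now yields
\begin{equation} \label{shift}
\begin{gathered}
J^{12,3}(v_\lambda\o v\o v')=v_\lambda\o\sigma_\lambda(J)(v\o v'),\\
(1\o1\o v_\kappa^*)J^{1,23}=J\,(1\o1\o v_\kappa^*).
\end{gathered}
\end{equation}

In the first identity take $v=v^-\in V_\nu^*$. We have $V_\nu^*=U^+v^-$, and $u(v_\lambda\o v^-)=v_\lambda\o uv^-$ for $u\in U^+$. By (F4) and naturality, the first component of $J$ therefore acts on vectors of a given weight $\mu$ through $U^+$. This holds simultaneously for any finite set of modules. Since the weight spaces of $U^+$ are finite dimensional, one formal series works for all modules. Dually, the second identity shows that the second component acts through $U^-$.

Thus $J$ acts on $V[\mu]\o V'[\nu]$ by a unique series $j(\mu,\nu)$ in $\A\o U^+\o U^-$. By \eqref{shift}, $j(\lambda+\mu,\nu+\kappa)=\sigma_\lambda j(\mu,\nu)$ for dominant $\lambda,\kappa$. So $j(\mu,\nu)=\sigma_\mu(j)$ with $j=j(0,0)$. By \eqref{norm}, the only term of $j$ with $\beta=0$ or $\gamma=0$ is $1$. \qs

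\subsection{The choice of the chamber}

In the situation of Proposition \ref{tri}, put $\varphi(\mu)=\Phi_\mu(0)$. Then \eqref{trace} says that
$$\sum_\mu\dim V[\mu]\,\varphi(\nu+\mu)=(\ch V)(q^{2\rho})\,\varphi(\nu).$$
The point $q^{2\rho}$ has trivial stabilizer in $W$, so the fiber of the quotient map by $W$ through it is reduced. Hence
\begin{equation} \label{phi}
\varphi(\mu)=\sum_{w\in W}C_wq^{(2w\rho,\mu)},\qquad C_w\in\C.
\end{equation}
Call the twist \emph{normal} if it is as in Proposition \ref{tri}, the series $j$ is homogeneous, and $C_1\ne0$.

\begin{prop} \label{normal}
Every dynamical twist is gauge equivalent to a normal one over a $W$-conjugate of $\l$.
\end{prop}

{\it Proof.} Apply Propositions \ref{top} and \ref{tri}, and choose $w$ with $C_w\ne0$. Suppose that $j_{\beta\gamma}$ is nonzero at the point $\bar\mu$. Since $J$ commutes with $\Phi$, we get $\varphi(\mu+\nu+\beta-\gamma)=\varphi(\mu+\nu)$ for all $\nu$. So $(w\rho,\beta-\gamma)=0$.

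Thus $J$ preserves the grading by $(w\rho,\cdot)$. The projections to the summands $V_\lambda[w\lambda]\o L_{w\lambda}$ therefore form a new $\emptyset$-top, for the projection $\mu\mapsto\overline{w\mu}$. Apply Proposition \ref{tri} to it. The new function $\varphi$ is $\mu\mapsto\varphi(w\mu)$, so now $C_1\ne0$. The argument of the first paragraph, with $w=1$, shows that the new $j$ is homogeneous. \qs

\section{Stable subobjects} \label{st}

Fix a normal twist, and let $c^\F=J^{-1}cJ$ be the braiding on $\F(V)\o\F(V')$. A subobject $S\subset\F(V)$ is \emph{stable} if
$$c^\F(S\o\F(V'))\subset\F(V')\o S\qquad\text{for all }V'.$$
The aim of this section is to prove that stable subobjects are $U^+$-submodules.

\begin{lemma} \label{gr}
Every stable subobject has the form $\bigoplus S[\mu]\o L_\mu$ for a $P$-graded subspace of $V$, which we also denote by $S$.
\end{lemma}

{\it Proof.} Let $S_x=\bigoplus_yS_{xy}\subset V$. Stability gives
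$$\dim V'\cdot\dim S_x\le\sum_\nu\dim V'[\nu]\cdot\dim S_{x+\bar\nu}.$$
Applying this at a point where $\dim S_x$ is maximal, we see that $\dim S_x$ is constant.

Let $V'$ be simple with lowest weight $\kappa$. The component $\F(V)\o L_\kappa\to L_\kappa\o\F(V)$ of $c^\F$ is the operator $\varepsilon_\kappa$ which acts on $V[\mu]$ by $q^{(\mu,\kappa)}s(\mu,\kappa)$. So $S_{x+\bar\kappa}=\varepsilon_\kappa S_x$ for all antidominant $\kappa$, and hence for all $\kappa\in P$.

If $\mu\ne\mu'$ and $\kappa=\mu-\mu'\in P_0$, then the eigenvalues of $\varepsilon_\kappa$ on $V[\mu]$ and $V[\mu']$ differ by the factor $q^{(\kappa,\kappa)}\ne1$. So $S_x$ is $P$-graded, and then it does not depend on $x$. \qs

\medskip
Let $\PP_\pm$ be the subalgebra of $U_\pm$ consisting of the elements which preserve all stable subspaces of all modules. It contains $U^0$. By the \emph{$U^\pm$-coefficients} of a series we mean the elements of $U^\pm$ obtained from its weight components by applying linear functionals to the other two factors.

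\begin{lemma} \label{co}
The $U^+$-coefficients of $\Theta j$ lie in $\PP_+$, and the $U^-$-coefficients of $j$ lie in $\PP_-$. Moreover, $\Delta\PP_\pm\subset U_\pm\o\PP_\pm$.
\end{lemma}

{\it Proof.} Let $S\subset V$ be stable. The element
$$\text{flip}\circ c^\F=(J^{21})^{-1}\cdot(q^\Omega\Theta J)$$
of $\A\o\End(V\o V')$ preserves $\A\o S\o V'$. Write it as a block matrix according to the height in $V$. The first factor is lower triangular and unipotent. The second is upper triangular, with diagonal part $q^\Omega$. Gaussian elimination expresses the blocks of both factors through the blocks of the product and the operators $q^{\pm\Omega}$. So both factors preserve $\A\o S\o V'$. Since $V'$ is arbitrary, the first statement follows from (F4).

For any $V''$, the subobject $\F(V'')\o S$ is stable by the hexagon identity. By the first statement, $J$ maps it onto the subobject corresponding to $V''\o S$. So $\Delta\PP_\pm$ preserves $V''\o S$ for all $V''$, which proves the second statement. \qs

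\begin{prop} \label{stab}
Every stable subspace is a $U^+$-submodule.
\end{prop}

{\it Proof.} Suppose that $S$ is stable and $E_kS\not\subset S$. Then $E_k\notin\PP_+$. By Lemma \ref{co}, the coefficient of $E_k\o F_k$ in $\Theta j$ is zero. So its coefficient in $j$ is $-1$, and $F_k\in\PP_-$.

Put $\omega=\sum_\mu\dim S[\mu]\cdot\mu$. Suppose that a root element $e$ of weight $\beta$ preserves $S$. If $n=-(\mu,\beta^\vee)\ge0$, then $e^n:V[\mu]\to V[s_\beta\mu]$ is bijective, by the representation theory of quantum ${\mathfrak{sl}}_2$. Hence $\dim S[s_\beta\mu]\ge\dim S[\mu]$, and $(\omega,\beta)\ge0$.

If $(\omega,\beta)=0$, all these maps restrict to bijections on $S$. Then $S$ is spanned by the $e$-strings through its vectors $v\in S[\mu]$ with $e^{n+1}v=0$. These are lowest weight vectors, so $S$ is a submodule for this quantum ${\mathfrak{sl}}_2$. Taking $e=F_k$, we conclude that $(\omega,\alpha_k)<0$.

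On the other hand, Theorem \ref{hs} now gives $(\omega,\beta)\ge0$ for all weights $\beta$ of $\PP_\pm$. Let $\lambda$ be the dominant conjugate of $\omega$, and let $v_\omega\in V_\lambda$ be the extremal vector of weight $\omega$. Every element of $\PP_\pm$ of weight $\beta\ne0$ kills $v_\omega$, because $\omega+\beta$ is longer than $\omega$. By Lemma \ref{co},
$$c^\F(v_\omega\o v)=q^{(\omega,|v|)}\,v\o v_\omega.$$
Take the partial trace of $c^\F$ on $\F(V_\lambda)\o\F(V_\lambda)$ and evaluate it on $v_\omega$. Only $v=v_\omega$ contributes, so (F2) gives
$$q^{(\omega,\omega)}\Phi_\omega(x)=q^{(\lambda,\lambda+2\rho)}\qquad\text{for all }x.$$
Thus $\varphi(\mu+\omega)=q^{(2\rho,\lambda)}\varphi(\mu)$ for all $\mu$. Since $C_1\ne0$ in \eqref{phi}, we get $(\rho,\omega)=(\rho,\lambda)$. So $\omega=\lambda$ is dominant, which contradicts $(\omega,\alpha_k)<0$. \qs

\section{Recovering the triple} \label{tr}

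Let $M_{ik}\in\A_{\alpha_i-\alpha_k}$ be the coefficient of $E_i\o F_k$ in a homogeneous series $j$. The matrix $M$ is block diagonal with respect to the heights of the simple roots. If there are several heights, $j$ might also contain terms $j_{\alpha_i\gamma}$ or $j_{\gamma\alpha_i}$ with $\gamma$ not simple. We call them \emph{mixed terms}.

\subsection{The Cayley transform}

\begin{lemma} \label{cay}
Let $j$ be a homogeneous solution of \eqref{star}, and let $\Gamma'$ be the set of simple roots of height less than $d$. Suppose that $j$ has no mixed terms of height less than $d$, and that $1+M$ is invertible on $\Gamma'$. Then there is a datum with $\Gamma_1,\Gamma_2\subset\Gamma'$ such that $\ell_ij=D_ij$ for all $i\in\Gamma'$.
\end{lemma}

{\it Proof.} All indices below run over $\Gamma'$. The coefficient of $E_i$ in the first component of \eqref{star} is
$$\sum\sigma_\kappa(a)\o\ell_i(u)K_i\o f+\sum M_{ik}\sigma_\kappa(a)\o[u,F_k]\o f=\sum M_{ik}\sigma_\kappa(a)\o K_k^{-1}u\o F_kf.$$
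By (F1) and (F4), this means that
\begin{equation} \label{pre}
\sum_k(1+M)_{ik}\,q^{(\kappa,\alpha_k)}\sigma_\kappa(\ell_kj)=\sum_kM_{ik}\,q^{-(\kappa,\alpha_k)}\sigma_\kappa\big(\K_k(r_k+F_k)j\big).
\end{equation}
Let $H=\text{diag}(q^{(\kappa,\alpha_k)})$. The coefficients of $1\o F_m$ in \eqref{pre} give
$$(1+M)H\sigma_\kappa(M)=MH^{-1}(1+\sigma_\kappa M).$$
So the matrix $\theta=(1+M)^{-1}M$ satisfies $\sigma_\kappa(\theta)=H^{-1}\theta H^{-1}$, that is,
$$\sigma_\kappa(\theta_{ik})=q^{-(\kappa,\alpha_i+\alpha_k)}\theta_{ik}.$$
In particular, each entry $\theta_{ik}\in\A_{\alpha_i-\alpha_k}$ is zero or invertible.

Let $\theta_{ik}$ and $\theta_{i'k'}$ be nonzero. Applying \eqref{comm} in both orders, we get
$$(\alpha_i-\alpha_k,\alpha_{i'}+\alpha_{k'})+(\alpha_{i'}-\alpha_{k'},\alpha_i+\alpha_k)=0,$$
which says that $(\alpha_i,\alpha_{i'})=(\alpha_k,\alpha_{k'})$. Distinct simple roots have nonpositive inner product, so $i=i'$ if and only if $k=k'$. Thus the nonzero entries of $\theta$ are the entries $\theta_k=\theta_{Tk,k}$ for a generalized triple $T$, and they form a datum.

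Finally, multiply \eqref{pre} by $(1+M)^{-1}$ and use $\theta H^{-1}=H\sigma_\kappa(\theta)$. The result is $\ell_ij=D_ij$. \qs

\begin{lemma} \label{inv}
For a normal twist without mixed terms of height $d$, the block of $1+M$ of height $d$ is invertible.
\end{lemma}

{\it Proof.} Let $\lambda$ be regular dominant. Let $S\subset\F(V_\lambda)$ be the largest subobject such that $(1\o v_\lambda^*)c^\F$ vanishes on $S\o\F(V')$ for all $V'$. The hexagon identity for $c_{V_\lambda,V'\o V''}$ shows that $S$ is stable. Taking $V'$ trivial, we see that $v_\lambda\notin S$. So $S=0$ by Proposition \ref{stab}.

If the block is not invertible, then it is not invertible over some $\A(x)$. So there are elements $y_i\in\A_{\pi-\alpha_i}$, not all zero, with $\sum_iy_i(1+M)_{ik}=0$ for all $k$. Choose $v_i\in V_\lambda[\lambda-\alpha_i]$ with $E_iv_i=v_\lambda$, and consider the nonzero morphism
$$y=\sum_i\sigma_{\lambda-\pi}(y_i)\o v_i:\ L_{\lambda-\pi}\to\F(V_\lambda).$$
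By \eqref{norm}, $(1\o v_\lambda^*)c^\F=(v_\lambda^*\o1)q^\Omega\Theta J$. By \eqref{comm},
$$(v_\lambda^*\o1)\Theta J(y\o v')=\sum_{i,k}\sigma_{\lambda-\pi}\big(y_i(1+M)_{ik}\big)\o F_kv'=0.$$
So the image of $y$ lies in $S=0$, a contradiction. \qs

\subsection{Proof of part (ii)}

By Proposition \ref{normal}, we may assume that the twist is normal.

We first record a symmetry. Let $\iota$ be the automorphism of $U$ which exchanges $E_i$ with $F_i$ and inverts $K_i$. It reverses the coproduct. The map $(az_\pi)^\dagger=az_{-\pi}$ is an anti-isomorphism from $\A$ to the algebra attached to the transposed bicharacter, and it commutes with all $\sigma_\mu$. Apply $\dagger$ and $\iota$ to \eqref{star}, reverse the order of the three components, and apply $\sigma_{-\kappa}$. We find that
$$j^\dagger=\sum a^\dagger\o\iota(f)\o\iota(u)$$
also satisfies \eqref{star}. Its matrix is the $\dagger$-transpose of $M$.

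We prove by induction on $d$ that there are no mixed terms of height $d$, and that the block of $1+M$ of height $d$ is invertible. Assume this for smaller heights, and let $\Gamma'$ be as in Lemma \ref{cay}. By that lemma, the part of $j$ which involves only generators from $\Gamma'$ solves \eqref{E} for $\Gamma'$. By Proposition \ref{reg}, applied to $\Gamma'$, there are no nonzero singular vectors for $\Gamma'$.

Let $\hgt\alpha_m=d$, and write the sum of the mixed terms $j_{\gamma\alpha_m}$ as $\delta\o F_m$. Then $\delta$ involves only generators from $\Gamma'$. The coefficient of $F_m$ in the equations $\ell_ij=D_ij$, $i\in\Gamma'$, says that $\delta$ is singular. So $\delta=0$. The same argument for $j^\dagger$ shows that the mixed terms $j_{\alpha_m\gamma}$ vanish. Lemma \ref{inv} completes the induction step.

Now Lemma \ref{cay} applies with $\Gamma'=\Gamma$. So $j$ solves \eqref{E} for some datum. By Proposition \ref{reg}, the datum is regular and $j$ is the specialization of $j_T$. Part (ii) is proved. \qs

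\section{The nondynamical case} \label{nd}

\subsection{Proof of part (iii)}

Let $\l=0$, so that $P_0=P$. Multiplying \eqref{seq} over a cycle of $T$, with $\mu$ the sum of the roots in the cycle, gives $q^{2(\mu,\mu)}=1$. This is impossible, so $T$ is nilpotent.

The gauge class of $\J_{T,b,\vartheta}$ depends only on $(T,s)$. Indeed, bicharacters with the same $s$ are cohomologous. The vectors $T\alpha_k-\alpha_k$ are linearly independent, so conjugation by the maximal torus multiplies the $\vartheta_k$ by arbitrary nonzero numbers. By (i) and (ii), the pairs $(T,s)$ thus map onto the set of gauge classes.

It remains to recover $(T,s)$ from the functor $\F$ of $\J_{T,b,\vartheta}$. The height grading defines tensor automorphisms of $\F$, and $\Phi$ commutes with them. So the projections to the vectors $v_\lambda$ form a $\emptyset$-top. By \eqref{norm}, Proposition \ref{tri} returns the given twist for this top. In particular, $\Phi$ acts on $V[\mu]$ by a character $\Phi_\mu$ of $P$.

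We have $c^\F(v_\lambda\o v)=q^{(\lambda,|v|)}J^{-1}(v\o v_\lambda)$. Only the part of $J^{-1}$ of total weight zero contributes to the diagonal entry of the partial trace at $v_\lambda$. This part is $1$, because $T\beta\ne\beta$ for $\beta\ne0$. So (F2) gives $\Phi_\lambda=q^{(2\rho,\lambda)}$, and the top consists of spectral projections of $\Phi$.

Hence an isomorphism between two such functors preserves the tops. It then commutes with the maps $\Psi_\lambda$, so it is induced by a rescaling of the lines $L_\mu$. Such a rescaling preserves $s$ and induces a graded isomorphism of the algebras $\A$ which matches the matrices $M$. By \eqref{E}, the nonzero entries of $(1+M)^{-1}M$ are the $\theta_k$, so the triples agree as well. \qs

\subsection{Hecke symmetries}

Let $\check R$ be a Hecke symmetry on $\C^n$, that is, a solution of the braid relation with $(\check R-q)(\check R+q^{-1})=0$. It is called \emph{closed} if its partial transpose is invertible. Take $G=GL_n$ with the standard inner product.

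\begin{corr}
Let $q$ not be a root of unity. Let $\check R$ be a closed Hecke symmetry on $\C^n$ whose exterior algebra has Hilbert series $(1+z)^n$. Then, after a change of basis in $\C^n$, $\check R$ is the operator $\J^{-1}c\J$ on the tensor square of the vector representation, where $\J$ is the twist attached to a pair $(T,s)$.
\end{corr}

{\it Proof.} By \cite{Ha}, the comodule category of the Hopf algebra attached to a closed Hecke symmetry depends, as a braided category with its generating object, only on $q$ and the numbers of zeros and poles of this Hilbert series. So there is a fiber functor on $\CC$ which takes the vector representation to $\C^n$ and its braiding to $\check R$. It preserves the dimensions of the exterior powers. These generate the representation ring together with the inverse of the determinant, so all dimensions are preserved. Now apply Theorem \ref{mt}(iii). \qs

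\section{Examples} \label{es}

{\bf 1.} Let $G=SL_3$ and $\l=0$, with $(\alpha_i,\alpha_i)=2$. An alternating bicharacter is determined by its value $\zeta=s(\omega_1,\omega_2)$ on the fundamental weights. For the empty triple, $\zeta\in\C^*$ is arbitrary. For $T\alpha_1=\alpha_2$, equation \eqref{seq} says that $\zeta^3=q^{-1}$, and
$$j_T=\sum_{n\ge0}\frac{\theta_1^n\o E_2^n\o F_1^n}{[n]_q!}.$$
For $T\alpha_2=\alpha_1$ it says that $\zeta^3=q$. So the gauge classes of twists form one copy of $\C^*$ and six further points, which are of Cremmer-Gervais type.

\medskip
\noindent{\bf 2.} Let $\l=\h$, with $G$ arbitrary. Then $P_0=0$, so $T$ is the identity map of a subset $\Gamma_1\subset\Gamma$, and we may take $b=1$. By (F1), the singular vectors at $x$ are the singular vectors of the lowest weight Verma module for $\Gamma_1$ in which $K_k^2$ acts on the lowest vector by $\vartheta_k(x)^{-1}$. By the determinant formula \cite{DK}, the datum is regular if and only if
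$$\prod_k\vartheta_k(0)^{n_k}\notin q^{(\alpha,\alpha)\Z}$$
for all positive roots $\alpha=\sum n_k\alpha_k$ in the span of $\Gamma_1$. Thus, up to the Weyl group, every semisimple module category over $\CC$ with the fusion rules of the maximal torus comes from the ABRR twist of a Levi subgroup at such a parameter. In type $A$ these module categories were classified in \cite{Ho}.

\end{document}
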